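\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Asymmetric exclusion with discontinuous rates]{Hydrodynamic limit of asymmetric exclusion\\ with discontinuous rates in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the Euler hydrodynamic limit for asymmetric exclusion processes on $\Z^d$, $d\ge2$, whose jump rates are discontinuous across a curved interface. The rates on the two sides are unrelated, and those of the jumps across the interface are arbitrary, so that slow membranes are included. The limit is the unique solution of a conservation law with discontinuous flux in which the current through the interface is capped by a constant depending only on the normal direction.

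\smallskip
We adapt the method of singular values and interface profiles that Andreianov and Mitrovi\'c devised for the vanishing viscosity limit. No invariant measure has to be known near the interface. The profiles are extracted from microscopic Riemann problems, which we show to be asymptotically deterministic and strongly compact.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The asymmetric exclusion process is the basic microscopic model behind the conservation law
\begin{equation}\label{eq:law}
\pa_t u+\Div\big(u(1-u)\,m(x)\big)=0,\qquad u|_{t=0}=u_0 .
\end{equation}
Particles perform random walks with drift $m$ on $\Z^d$, and jumps to occupied sites are suppressed. When the rates are translation invariant, Rezakhanlou \cite{Re} proved in every dimension that the density converges, under Euler scaling, to the Kruzhkov solution of \eqref{eq:law}. Covert and Rezakhanlou \cite{CR} extended this to smoothly varying speeds. For a discontinuous speed, or a blockage, they obtained only upper and lower bounds.

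\subsection{Discontinuous rates and the selection problem}

Let $\Omega_1\subset\R^d$ be open with locally Lipschitz boundary $\Sigma$, and let $\Omega_2=\R^d\setminus\overline{\Omega_1}$. At scale $N$, the sites of $A_N=N\Omega_1\cap\Z^d$ have \emph{phase} $1$ and the other sites have phase $2$. A particle at a site $x$ of phase $i$ jumps to an empty site $y$ of phase $j$ at rate $c_{ij}(y-x)$. We assume that
\begin{equation}\label{eq:rates}
\begin{array}{l}
\text{the four functions $c_{ij}\ge0$ have finite support,}\\
\text{the random walks with rates $c_{11}$ and $c_{22}$ are irreducible on $\Z^d$.}
\end{array}
\end{equation}
The choice $c_{ij}=\lambda_ic$ describes a discontinuous speed. The choice $c_{11}=c_{22}=c$, $c_{12}=c_{21}=\lambda c$ with $\lambda<1$ describes a slow membrane, the analogue of the slow bond of Janowsky and Lebowitz \cite{JL}. The expected limit is \eqref{eq:law} with
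$$
m(x)=m_j:=\sum_z z\,c_{jj}(z)\quad\text{in }\Omega_j .
$$
This equation has infinitely many $L^1$-contractive notions of solution \cite{AMV,AKR}. One must show that the particles select one of them, and say which. The following results are known.

\smallskip\noindent$\bullet$
In dimension one, Sepp\"al\"ainen \cite{Se} treated the totally asymmetric process with a slow bond, and Georgiou, Kumar and Sepp\"al\"ainen \cite{GKS} treated discontinuous speeds. Both works use last passage percolation. Bahadoran \cite{Ba04} treated local perturbations of a wider class of attractive systems; this is the work closest to ours. Chen, Even and Klingenberg \cite{CEK} considered zero range processes.

\smallskip\noindent$\bullet$
In several dimensions, Bahadoran \cite{Ba12} treated domains in contact with reservoirs designed to preserve a product measure. Slow membranes have been studied for symmetric dynamics, where the limit is parabolic \cite{FT}.

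\smallskip\noindent$\bullet$
For the limit equation, the multidimensional theory mostly concerns the vanishing viscosity solution; see \cite{AM} and, without non-degeneracy assumptions, \cite{Mi}. A membrane selects a different solution in general.

\smallskip
We know of no hydrodynamic limit for asymmetric dynamics across an interface in dimension $d\ge2$. There are three obstacles. Height functions are no longer available. The invariant measures near the interface are unknown, and the environment there is in general only quasi-periodic. Finally, the flux in \eqref{eq:law} is linearly degenerate in $d-1$ directions, so nothing obviously prevents the interface from emitting mesoscopic oscillations.

\subsection{Singular values and the flux limiter}

Our starting point is the work of Andreianov and Mitrovi\'c \cite{AM}. They refine the entropy inequalities by giving the solution \emph{singular values} on the interface. They do not obtain these values by compactness. Instead, they reconstruct them from the traces of the limit, by comparing the approximate solutions with stationary profiles of a flat interface with frozen coefficients. We carry this idea over to particle systems. Since a membrane separates the two sides, we need one singular value on each side.

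Let $\nu$ be the unit normal to $\Sigma$ pointing into $\Omega_2$, and put
$$
\theta(u)=u(1-u),\qquad \mu_j=m_j\cdot\nu .
$$
The singular values $p=(p_1,p_2)$ will belong to a set $\G_\nu\subset[0,1]^2$. If $\mu_1,\mu_2>0$, it is defined by
\begin{equation}\label{eq:germ}
\mu_1\theta(p_1)=\mu_2\theta(p_2)=\Phi(p):=\min\big\{\mu_1\theta(p_1\wedge\tfrac12),\ \mu_2\theta(p_2\vee\tfrac12),\ J(\nu)\big\}.
\end{equation}
The number $J(\nu)\in[0,\frac14\min_j|\mu_j|]$ is the \emph{flux limiter}. If $\mu_1,\mu_2<0$, we exchange the two indices and replace $\mu_j$ by $|\mu_j|$. This case is symmetric to the previous one, and we will not discuss it separately. If $\mu_1\mu_2\le0$, the set $\G_\nu$ is defined by $\mu_1\theta(p_1)=\mu_2\theta(p_2)=0$. Conditions of the type \eqref{eq:germ} are classical in dimension one \cite{AMV,CG,AKR}.

\subsection{Main result and ideas of the proof}

Call a direction \emph{rational} if it is proportional to an integer vector. Call $x_0\in\Sigma$ a \emph{good point} if $\Sigma$ is $C^1$ near $x_0$ and either $\nu(x_0)$ is irrational or $\Sigma$ coincides with a hyperplane near $x_0$. We assume that
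\begin{equation}\label{eq:good}
\text{$\mathcal H^{d-1}$-almost every point of $\Sigma$ is good.}
\end{equation}
This holds for polyhedra, for piecewise real analytic hypersurfaces and for strictly convex $C^1$ bodies.

We prove that, for $d\ge2$ and under \eqref{eq:rates},\eqref{eq:good}, \emph{the particle density converges to the unique solution of \eqref{eq:law} with singular values in $\G_\nu$, for a limiter $J$ that depends only on the rates}. The number $J(\nu)$ is the asymptotic current through a flat interface with normal $\nu$, when the upstream side is initially full and the downstream side is empty.

The proof has three parts.

\smallskip\noindent 1.
We replace stationary profiles by \emph{approximate} ones. These are pairs of Bernoulli measures that the dynamics moves by $o(L)$ particles per unit area in a long time $L$. Restarting such a profile periodically gives an entropy inequality on the curved interface. The comparison with stationary states of a defect goes back to \cite{Ba04}, and the restarting is reminiscent of the Glimm-type scheme of \cite{BGRS}.

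\smallskip\noindent 2.
We construct the profiles from flat Riemann problems, and this is the main step. The entropy estimate of \cite{GPV} excludes oscillations below the scale $\sqrt N$. A Liouville property of the Burgers equation then excludes oscillations along the drift on every multiple of that scale. A variance inequality shows that averages over the resulting tubes are deterministic. What remains is one-dimensional and is handled by compensated compactness, which was used for lattice gases in \cite{FrT}.

\smallskip\noindent 3.
For a curved interface we know at first only that the limit is measure-valued. We attach singular values to each quantile of its weak traces, and deduce that it is a function.

\subsection{Outline of the paper}

Section~\ref{sec:macro} deals with the limit equation. Section~\ref{sec:micro} derives the entropy inequalities from the particle system. Section~\ref{sec:flat} treats the flat interface and constructs $J$. Section~\ref{sec:curved} concludes for general interfaces. The results are summarized by Definition~\ref{def:adm} and Theorems~\ref{th:uniq}, \ref{th:J} and \ref{th:main}; the last of these is the hydrodynamic limit.

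\section{Admissible solutions of the limit equation}\label{sec:macro}

In this section $J$ is an arbitrary limiter. We write $S=(0,\infty)\times\Sigma$, $\nu_1=\nu$, $\nu_2=-\nu$, and
$$
f_j=\theta\,m_j,\qquad g_j=f_j\cdot\nu_j,\qquad Q_j(u,k)=\one_{u>k}\big(f_j(u)-f_j(k)\big).
$$
We also put $Q_j^+(u,k)=Q_j(u,k)$ and $Q_j^-(u,k)=Q_j(k,u)$. Integrals over $S$ are taken with respect to $\mathcal H^d$.

\subsection{Definition of solution and interface traces}

\begin{definition}\label{def:adm}
A measurable function $u:(0,\infty)\times\R^d\to[0,1]$ is an admissible solution of \eqref{eq:law} if there is a measurable $p=(p_1,p_2)$ on $S$, with $p\in\G_\nu$ a.e., such that
\begin{multline}\label{eq:adm}
\int_0^\infty\!\!\int_{\Omega_j}\big((u-k)^\pm\pa_t\psi+Q_j^\pm(u,k)\cdot\nabla\psi\big)+\int_{\Omega_j}(u_0-k)^\pm\psi(0,\cdot)\\
\ge\int_S Q_j^\pm(p_j,k)\cdot\nu_j\,\psi
\end{multline}
for $j=1,2$, all $k\in[0,1]$ and all $0\le\psi\in C^1_c([0,\infty)\times\R^d)$.
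\end{definition}

For two pairs $p,\tilde p$ we set $\kappa(p,\tilde p)=\sum_jQ_j(p_j,\tilde p_j)\cdot\nu_j$.

\begin{lemma}\label{lem:germ}
Let $\mu_1,\mu_2>0$. Let $\alpha\in\G_\nu$ be the pair with $\alpha_1\ge\frac12\ge\alpha_2$ and $\mu_1\theta(\alpha_1)=\mu_2\theta(\alpha_2)=J$.
\begin{enumerate}
\item[(i)] If $p,\tilde p\in\G_\nu$, then $\kappa(p,\tilde p)\ge0$.
\item[(ii)] If $\mu_1\theta(p_1)=\mu_2\theta(p_2)$ and $\kappa(p,\alpha)\ge0$, then $p\in\G_\nu$.
\item[(iii)] For every $b\in[0,1]^2$ there is $k\in\G_\nu$ such that, for $j=1,2$,
$$
(k_j-b_j)\big(g_j(s)-g_j(k_j)\big)\ge0\quad\text{for all $s$ between $b_j$ and $k_j$.}
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\kappa(p,\tilde p)=(\one_{p_1>\tilde p_1}-\one_{p_2>\tilde p_2})(\Phi(p)-\Phi(\tilde p))$. The function $\Phi$ is nondecreasing in $p_1$ and nonincreasing in $p_2$.

(ii) Let $q=\mu_1\theta(p_1)$, so that $\kappa(p,\alpha)=(\one_{p_1>\alpha_1}-\one_{p_2>\alpha_2})(q-J)$. If $q>J$, then $p_1<\alpha_1$ and $p_2>\alpha_2$, which gives $\kappa<0$. So $q\le J$, and all three entries of the minimum in \eqref{eq:germ} are at least $q$. If $q<J$, then $p_1\le\alpha_1$ or $p_2>\alpha_2$. This forces $p_1<\frac12$ or $p_2>\frac12$, so one entry equals $q$.

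(iii) Let $q=\Phi(b)$. Take $k_1=b_1$ if $b_1\le\frac12$ and $\mu_1\theta(b_1)=q$. Otherwise let $k_1\ge\frac12$ solve $\mu_1\theta(k_1)=q$. Take $k_2=b_2$ if $b_2\ge\frac12$ and $\mu_2\theta(b_2)=q$. Otherwise let $k_2\le\frac12$ solve $\mu_2\theta(k_2)=q$. If the second alternative occurs on both sides, then $q=J$. Hence $\Phi(k)=q$ in all cases. The sign conditions follow from the concavity of $\theta$ and from $\mu_1\theta(b_1\wedge\frac12)\ge q$, $\mu_2\theta(b_2\vee\frac12)\ge q$.
\end{proof}

A Young measure $(\mathfrak m_{t,x})$ on $[0,1]$ is a \emph{local solution} with datum $u_0$ if the left-hand side of \eqref{eq:adm}, averaged with respect to $\mathfrak m_{t,x}(du)$, is nonnegative whenever $\psi$ is supported in $[0,\infty)\times\Omega_j$. As usual \cite{DiP}, the datum is then attained strongly: the time averages of $\int|u-u_0(x)|\,\mathfrak m_{t,x}(du)$ over $(0,\tau)$ tend to $0$ in $L^1_{loc}$ as $\tau\to0$.

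Write $z=(t,x)$, $D=(\pa_t,\nabla)$, $\mathbf a_j=(1,f_j')$ and $\chi(z,k)=\mathfrak m_z((k,1])$. For $\psi\in C^1_c((0,\infty)\times\R^d)$ put
$$
M_{j,k}(\psi)=\int_{(0,\infty)\times\Omega_j}\int_k^1\chi(z,s)\,\mathbf a_j(s)\cdot D\psi\,ds\,dz .
$$
This is the averaged first integral in \eqref{eq:adm}, with the sign $+$. The field in it is bounded, and $M_{j,k}\ge0$ away from $S$. Cutting $\psi$ off near $S$ shows that $M_{j,k}$ is the sum of a nonnegative, locally finite measure carried by $(0,\infty)\times\Omega_j$ and a measure on $S$ with a bounded density $G_j(k)=G_j(z,k)$.

The next two lemmas are in the spirit of \cite{Sz,Va}.

\begin{lemma}\label{lem:trace}
Let $\mathfrak m$ be a local solution. For a.e. $z\in S$, with tangent hyperplane $\Pi$, there is a nonincreasing function $X_j:(0,1)\to[0,1]$ such that, as $r\to0$,
\begin{enumerate}
\item[(a)] $g_j'(k)\chi(z+ry,k)\to g_j'(k)X_j(k)$ weakly-$*$ in $(y,k)$, for $y$ in the half-space $\{y\cdot(0,\nu_j)<0\}$;
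\item[(b)] $r^{-d}M_{j,k}\big(\psi(\frac{\cdot-z}r)\big)\to G_j(k)\int_\Pi\psi$ for all $k$ and $\psi$, and $G_j(k)=\int_k^1g_j'X_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the differentiation theorem for measures, the convergence in (b) holds at a.e. $z$ for all rational $k$. Extend $\chi$ by zero outside phase $j$, and let $\chi^0$ be a weak-$*$ limit point of $\chi(z+ry,k)$. It vanishes outside the half-space, and
$$
\int\!\!\int_k^1\chi^0(y,s)\,\mathbf a_j(s)\cdot D\psi\,ds\,dy=G_j(k)\int_\Pi\psi
$$
for rational $k$. Hence $G_j$ extends to a Lipschitz function, and both this identity and the convergence in (b) hold for all $k$. Differentiating, we get for a.e. $k$
$$
\int\chi^0(y,k)\,\mathbf a_j(k)\cdot D\psi\,dy=-G_j'(k)\int_\Pi\psi .
$$
If $g_j'(k)\neq0$, then $\mathbf a_j(k)$ is transversal to $\Pi$. Integration along its direction gives $\chi^0(\cdot,k)=-G_j'(k)/g_j'(k)$ in the half-space. If $g_j'(k)=0$, test functions concentrating on $\Pi$ give $G_j'(k)=0$. Thus $g_j'\chi^0=-G_j'$ in the half-space, for every limit point. We take for $X_j$ the average of one limit point over a ball in the half-space.
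\end{proof}

\subsection{Uniqueness and $L^1$ contraction}

\begin{lemma}\label{lem:kato}
For two local solutions and $0\le\psi\in C^1_c((0,\infty)\times\R^d)$,
\begin{equation}\label{eq:kato}
\int_{(0,\infty)\times\Omega_j}\int_0^1\chi(1-\tilde\chi)\,\mathbf a_j\cdot D\psi\,dk\,dz\ \ge\ \int_S\psi\int_0^1g_j'X_j(1-\tilde X_j)\,dk .
\end{equation}
\end{lemma}

\begin{proof}
By a partition of unity we may assume that $\psi$ has small support. There is then a smooth probability density $\rho$, supported in a cone of inward directions, such that $z+ry\in(0,\infty)\times\Omega_j$ for small $r$, whenever $y\in\operatorname{supp}\rho$ and $z\in\operatorname{supp}\psi$ lies in $(0,\infty)\times\overline{\Omega_j}$. We double the variables with the test function $\psi(z)r^{-d-1}\rho(\frac{z'-z}r)$.

In the variable $z$ we use $M_{j,k}\ge G_j(k)\mathcal H^d|_S$ and integrate in $k$ against $\tilde{\mathfrak m}_{z'}$. In the variable $z'$ the test function is supported away from $S$. There we use the entropy inequality with the sign $-$ for $\tilde{\mathfrak m}$, and integrate in $k$ against $\mathfrak m_z$. The sum of the two inequalities is \eqref{eq:kato}, with both $\tilde\chi$ and $\tilde X_j$ replaced by $\int\tilde\chi(z+ry,k)\rho(y)\,dy$. We let $r\to0$, using Lemma~\ref{lem:trace}(a) on the right-hand side.
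\end{proof}

\begin{theorem}\label{th:uniq}
There is a constant $C$ such that any two admissible solutions satisfy, for all $R>0$ and a.e. $t>0$,
$$
\int_{B_R}|u-\tilde u|(t,x)\,dx\le\int_{B_{R+Ct}}|u_0-\tilde u_0|\,dx .
$$
\end{theorem}

\begin{proof}
Taking the parts carried by $S$ in \eqref{eq:adm}, we find that, a.e. on $S$ and for all $k$,
$$
\int_k^1g_j'X_j\ge Q_j(p_j,k)\cdot\nu_j,\qquad \int_0^kg_j'(1-\tilde X_j)\ge Q_j(k,\tilde p_j)\cdot\nu_j .
$$
Let $\tilde\pi_j$ be the probability measure on $[0,1]$ with $\tilde\pi_j((k,1])=\tilde X_j(k)$ a.e. By Fubini's theorem,
\begin{align*}
\int_0^1g_j'X_j(1-\tilde X_j)&=\int G_j(k)\,\tilde\pi_j(dk)\ge\int Q_j(p_j,k)\cdot\nu_j\,\tilde\pi_j(dk)\\
&=\int_0^{p_j}g_j'(1-\tilde X_j)\ge Q_j(p_j,\tilde p_j)\cdot\nu_j .
\end{align*}
The sum over $j$ is at least $\kappa(p,\tilde p)$. This is nonnegative by Lemma~\ref{lem:germ}(i) if $\mu_1\mu_2>0$, and it is zero otherwise. So \eqref{eq:kato} gives the Kato inequality for $(u-\tilde u)^+$ in the whole space. We integrate it over a cone and then exchange $u$ and $\tilde u$.
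\end{proof}

\subsection{Construction of singular values}

We will use the trace theorem of Panov \cite{Pa} in the following form. If $u$ is a bounded Kruzhkov solution in $(0,\infty)\times\Omega_j$, there is a bounded function $p_j$ on the $C^1$ part of $S$ such that, for every $k$, the normal flux $Q_j(u,k)\cdot\nu_j$ has the strong $L^1_{loc}$ trace $Q_j(p_j,k)\cdot\nu_j$. In particular $G_j(k)=Q_j(p_j,k)\cdot\nu_j$, so \eqref{eq:adm} holds with this $p_j$. Where $\mu_j\ne0$, the function $p_j$ is the strong trace of $u$ itself.

\begin{proposition}\label{prop:crit}
Let $\mathfrak m$ be a local solution such that $G_1(0)+G_2(0)=0$ a.e. on $S$. Assume that, at a.e. point of $S$ where $\mu_1\mu_2>0$,
\begin{equation}\label{eq:adapted}
G_1(k_1)+G_2(k_2)\ge0
\end{equation}
for all $k\in\G_\nu$. Then $\mathfrak m=\delta_u$, where $u$ is an admissible solution.
\end{proposition}

\begin{proof}
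We claim that, a.e. on $S$,
\begin{equation}\label{eq:self}
\sum_j\int_0^1g_j'X_j(1-X_j)\ge0 .
\end{equation}
Let $\pi_j$ be the probability measure associated with $X_j$. Then $G_j(0)=\int g_j\,d\pi_j$, and the $j$-th term in \eqref{eq:self} equals $\iint_{s>s'}(g_j(s)-g_j(s'))\,\pi_j(ds)\pi_j(ds')$. If $\mu_1\mu_2\le0$, then $g_1$ and $g_2$ have the same sign. So $g_j=0$ holds $\pi_j$-a.e., and both terms vanish.

Now let $\mu_1,\mu_2>0$ and fix $\Lambda\in(0,1)$. Choose $b_j$ such that $X_j\ge\Lambda$ on $(0,b_j)$ and $X_j\le\Lambda$ on $(b_j,1)$. Let $k\in\G_\nu$ be given by Lemma~\ref{lem:germ}(iii); these are the singular values of the quantile $\Lambda$. We have
$$
\int_0^1g_j'\min(X_j,\Lambda)=\Lambda g_j(k_j)+G_j(k_j)+\int_{b_j}^{k_j}g_j'(X_j-\Lambda).
$$
The last integral is nonnegative. Indeed, if $k_j>b_j$, then on $(b_j,k_j)$ the function $\Lambda-X_j$ is a superposition of indicators of intervals $(s,k_j)$, and each of them contributes $g_j(s)-g_j(k_j)\ge0$. The case $k_j<b_j$ is symmetric. Since $g_1(k_1)+g_2(k_2)=0$, inequality \eqref{eq:adapted} gives
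$$
\sum_j\int_0^1g_j'\min(X_j,\Lambda)\ge0 .
$$
Now \eqref{eq:self} follows from $G_1(0)+G_2(0)=0$ and the identity
$$
X(1-X)=2\int_0^1\big(\min(X,\Lambda)-\Lambda X\big)\,d\Lambda .
$$

By \eqref{eq:self} and Lemma~\ref{lem:kato} with $\tilde\chi=\chi$, the integral of $\int_0^1\chi(1-\chi)\,dk$ over the sections of a cone does not increase in time. It vanishes initially, so $\mathfrak m=\delta_u$. Let $p$ be given by the trace theorem. Then \eqref{eq:adm} holds and $\mu_1\theta(p_1)=\mu_2\theta(p_2)$. If $\mu_1\mu_2\le0$, this means $p\in\G_\nu$. Otherwise \eqref{eq:adapted} with $k=\alpha$ reads $\kappa(p,\alpha)\ge0$, and Lemma~\ref{lem:germ}(ii) applies.
\end{proof}

\section{Microscopic entropy inequalities and interface profiles}\label{sec:micro}

\subsection{The coupling}

For all $i,j\in\{1,2\}$ and $x,y\in\Z^d$, let $\mathcal P_{ij}(x,y)$ be a Poisson process of rate $c_{ij}(y-x)$. These processes are independent of each other and of all initial data. Their points are called \emph{rings}.

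Let $A\subset\Z^d$ be the set of sites of phase $1$. The \emph{$A$-process} uses, on the bond $(x,y)$, the rings whose indices are the phases of $x$ and $y$. We denote their rate by $c(x,y)$. At such a ring, $(\eta(x),\eta(y))$ is replaced by $(\eta(x)\wedge\eta(y),\,\eta(x)\vee\eta(y))$. We write $\xi^{j,k}$ for the process in which all sites have phase $j$, started from the Bernoulli measure of density $k$. It is stationary.

Counting chains of rings gives the usual finite speed estimate, with constants $R_0$ and $C$:
\begin{equation}\label{eq:speed}
\begin{array}{l}
\text{if $r\ge R_0t$, then outside an event of probability $Ce^{-r}$ the value}\\
\text{$\eta_t(x)$ depends only on the initial values, phases and rings in $B_r(x)$.}
\end{array}
\end{equation}

Let $\eta,\zeta$ be two processes. Put $q_{xy}=\eta(x)(1-\eta(y))-\zeta(x)(1-\zeta(y))$ if $\eta\ge\zeta$ at both $x$ and $y$, and $q_{xy}=0$ otherwise. For $\psi\ge0$, a common ring on $(x,y)$ changes $\sum\psi\,(\eta-\zeta)^+$ by at most $(\psi(y)-\psi(x))q_{xy}$. Indeed, there is equality if $\eta$ and $\zeta$ are ordered on $\{x,y\}$, and otherwise the two discrepancies annihilate. Introduce the measures
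$$
e=\sum_x(\eta-\zeta)^+(x)\,\delta_x,\qquad
\mathbf q=\sum_{x,y}c(x,y)\,q_{xy}\,(y-x)\int_0^1\delta_{x+s(y-x)}\,ds .
$$
In any region where the two processes use the same rings, we obtain the microscopic Kato inequality
\begin{equation}\label{eq:microkato}
\pa_t\,\E e+\Div\E\mathbf q\le0 .
\end{equation}
For $\zeta\equiv0$ it is an equality, and $\mathbf q$ is the particle current.

For $L\ge1$ let $\|\eta\|_L=L^{-d}\sum_xe^{-|x|/L}|\eta(x)|$. Note that $|q_{xy}|\le(\eta-\zeta)^+(x)+(\eta-\zeta)^+(y)$, and that a ring used by only one of the processes creates at most two discrepancies. By Gronwall's lemma, an $A$-process $\eta$ and an $A'$-process $\zeta$ therefore satisfy
\begin{equation}\label{eq:contr}
\E\|\eta_t-\zeta_t\|_L\le C_T\big(\E\|\eta_0-\zeta_0\|_L+L\|\one_{A\triangle A'}\|_L\big),\qquad t\le TL .
\end{equation}

\subsection{Limit points}

From now on, $\eta=\eta^N$ is the $A_N$-process, and we assume that
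\begin{equation}\label{eq:init}
\text{the $\eta_0^N(x)$ are independent, and }\ \E\eta_0^N(\lfloor Nx\rfloor)\to u_0(x)\ \text{ in }L^1_{loc}.
\end{equation}
Let $\rho_\ell$ be a standard mollifier at scale $\ell$, convolved with the indicator of the unit cube. Then $\sum_y\rho_\ell(x-y)=1$. For a time-dependent measure $w$ we set $w^\ell(t,x)=(\rho_\ell*w_{Nt})(Nx)$. We identify $\eta$ with $\sum\eta(x)\delta_x$.

The next statement is the one-block estimate of \cite{Re}.

\begin{lemma}\label{lem:block}
There is a sequence $\ell=\ell_N\to\infty$, with $\ell_N=o(\sqrt N)$, for which $W_N=\eta^\ell$ has the following property. Let $\zeta=\xi^{j,k}$, with any coupling of the initial data, and let $\K\subset[0,\infty)\times\Omega_j$ be compact. Then
$$
\E\int_\K\Big(|e^\ell-(W_N-k)^+|+|\mathbf q^\ell-Q_j(W_N,k)|\Big)\to0 .
$$
The same holds with $\eta$ and $\zeta$ exchanged, for $(W_N-k)^-$ and $Q_j^-$.
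\end{lemma}

\begin{proof}
First fix $\ell$, and let $\K$ be a box. Consider the law of $(\eta_t,\zeta_t)$ seen from $x$, averaged over $(t,x)\in N\K$. Every limit point of these laws is translation invariant, and is stationary for the coupled dynamics of phase $j$. By \cite[Ch.~VIII, Lemma~3.2 and Theorem~3.9]{Li}, such a measure is carried by $\{\eta\ge\zeta\}\cup\{\eta\le\zeta\}$, and its marginals are mixtures of Bernoulli measures.

On the first set, $e=\eta-\zeta$ and $\mathbf q$ is the difference of the two currents. On the second set both vanish. By the law of large numbers, the quantity to be estimated tends to $0$ when $N\to\infty$ and then $\ell\to\infty$. The argument also applies when $k$ and the initial laws depend on $N$, so the convergence is uniform in them. A diagonal procedure gives $\ell_N$.
\end{proof}

A \emph{limit point} is a Young measure $\mathfrak m$ such that, along a subsequence, $\E\varphi(W_N)\to\int\varphi\,d\mathfrak m$ weakly-$*$ for every $\varphi\in C([0,1])$. Every subsequence has one.

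Couple $\eta_0$ and $\xi_0^{j,k}$ monotonically at each site. Then \eqref{eq:microkato} and Lemma~\ref{lem:block} show that every limit point is a local solution with datum $u_0$. For $\zeta\equiv0$, relation \eqref{eq:microkato} is an equality in the whole space. Hence $M_{1,0}+M_{2,0}=0$, and
\begin{equation}\label{eq:RH}
G_1(0)+G_2(0)=0\quad\text{a.e. on }S .
\end{equation}

\subsection{Comparison with approximate profiles}

Fix $k=(k_1,k_2)$ and $A\subset\Z^d$. Take $\xi^{1,k_1}$ and $\xi^{2,k_2}$ with independent initial data. They use disjoint families of rings, so the pair is stationary. Let $\xi$ be equal to $\xi^{1,k_1}$ on $A$ and to $\xi^{2,k_2}$ outside $A$. Let $\zeta$ be the $A$-process with $\zeta_0=\xi_0$, and put
$$
\Delta_L(A,k)=\E\|\zeta_L-\xi_L\|_L .
$$
By \eqref{eq:contr},
\begin{equation}\label{eq:cont}
|\Delta_L(A,k)-\Delta_L(A',k)|\le CL\|\one_{A\triangle A'}\|_L .
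\end{equation}
Let $H=H_\nu=\{x\in\Z^d:x\cdot\nu<0\}$.

\begin{definition}
The pair $k$ is a profile pair for $\nu$ if $\liminf_{L\to\infty}\Delta_L(H_\nu,k)=0$.
\end{definition}

\begin{lemma}\label{lem:lattice}
Let $\nu$ be a unit vector and $\delta\in(0,1)$. There is $R$ such that every $x\in\R^d$ is within distance $R$ of a point $w\in\Z^d$ with the following property.
\begin{enumerate}
\item[(i)] If $\nu$ is rational, then $\{y\in\Z^d:y\cdot\nu<x\cdot\nu\}=H+w$.
\item[(ii)] If $\nu$ is irrational, then $|(w-x)\cdot\nu|\le\delta$.
\end{enumerate}
In the irrational case we also have $\limsup_{L\to\infty}L\|\one_{\{|y\cdot\nu|\le\delta\}}\|_L\le C\delta$.
\end{lemma}

\begin{proof}
In the rational case the group $\Z^d\cdot\nu$ is discrete, and we let $w\cdot\nu$ be its least element not smaller than $x\cdot\nu$. In the irrational case the group is dense. Finitely many lattice vectors then have projections that are $\delta$-dense in $[-\sqrt d,\sqrt d]$, and (ii) follows. By density again, the slab $\{|y\cdot\nu|\le\delta\}$ has at least $1/(3\delta)$ disjoint lattice translates inside $\{|y\cdot\nu|\le2\}$. The indicator of the latter set has norm $O(1/L)$. A fixed translation changes the norm by a factor that tends to $1$.
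\end{proof}

\begin{proposition}\label{prop:profile}
Let $\mathfrak m$ be a limit point. At a.e. $(t_0,x_0)\in S$, inequality \eqref{eq:adapted} holds for every profile pair $k$ for $\nu(x_0)$.
\end{proposition}

\begin{proof}
Let $x_0$ be a good point such that Lemma~\ref{lem:trace} holds at $(t_0,x_0)$. Let $k$ be a profile pair for $\nu=\nu(x_0)$, and let $\eps>0$.

\smallskip\noindent
\emph{Freezing the interface.} We claim that there are $L\ge1/\eps$ and a neighbourhood $V$ of $x_0$ with the following property. For large $N$ and every $x\in\Sigma\cap V$, there is $w\in\Z^d$ such that
\begin{equation}\label{eq:frozen}
|w-Nx|\le L,\qquad \Delta_L(A_N-w,k)\le C\eps .
\end{equation}
Take $w$ and $R$ from Lemma~\ref{lem:lattice}, applied to $Nx$ with $\delta=\eps$. Choose $L\ge\max(R,1/\eps)$ with $\Delta_L(H,k)\le\eps$. If $\nu$ is irrational, we also require $L\|\one_{\{|y\cdot\nu|\le2\eps\}}\|_L\le C\eps$. Then choose $R'$ with $L\|\one_{\{|y|>R'\}}\|_L\le\eps$.

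Let $V$ be small and $N$ large. In the rational case, $A_N-w$ and $H$ coincide in $B_{R'}$, because $\Sigma$ is flat near $x_0$. In the irrational case they differ in $B_{R'}$ only within $\{|y\cdot\nu|\le2\eps\}$, because $\Sigma$ is $C^1$. In both cases \eqref{eq:cont} gives \eqref{eq:frozen}.

\smallskip\noindent
\emph{Restarting the profile.} Take $A=A_N$, and let $\zeta$ be the $A_N$-process that is reset to $\xi$ at the times $nL$. By stationarity,
$$
\omega(x)=\E|\zeta_{nL-}(x)-\xi_{nL}(x)|
$$
does not depend on $n\ge1$. Between two resets, \eqref{eq:microkato} holds for $(\eta,\zeta)$ in the whole space. A reset increases $\E(\eta-\zeta)^+(x)$ by at most $\omega(x)$. By \eqref{eq:speed}, at macroscopic distance from the interface $\zeta$ coincides with $\xi$ up to an exponentially small probability. So Lemma~\ref{lem:block} gives
$$
\sum_jM_{j,k_j}(\psi)\ge-\limsup_{N\to\infty}\frac1{LN^{d-1}}\int_0^\infty\sum_x\psi(t,x/N)\,\omega(x)\,dt\qquad(\psi\ge0).
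$$

Let $0\le\psi\le1$ be supported in $B_r(t_0,x_0)$, with $r$ small. The sites of $NB_r(x_0)$ within distance $R_0L$ of $N\Sigma$ are covered by $C(Nr/L)^{d-1}$ balls of radius $CL$, centred at points $w$ as in \eqref{eq:frozen}. The sum of $\omega$ over each ball is at most $C\eps L^d$. At the other sites $\omega(x)\le Ce^{-\dist(x,N\Sigma)}$ by \eqref{eq:speed}, so they contribute at most $C(Nr)^{d-1}$. Therefore
$$
\sum_jM_{j,k_j}(\psi)\ge-C(\eps+1/L)\,r^d\ge-2C\eps r^d,
$$
where $C$ does not depend on $\eps$. We let $r\to0$, using Lemma~\ref{lem:trace}(b), and then let $\eps\to0$.
\end{proof}

\section{The flat interface}\label{sec:flat}

In this section $\Omega_1=\{x\cdot\nu<0\}$, so that $A_N=H$, and $\mu_1,\mu_2>0$. The initial law is Bernoulli with density $b_j$ in phase $j$. We call this the Riemann problem with datum $b$.

\subsection{Strong compactness for Riemann problems}

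\begin{proposition}\label{prop:compact}
Let $d\ge2$. Every limit point of a Riemann problem has the form $\delta_{u(t,x\cdot\nu)}$.
\end{proposition}

\begin{proof}
Fix $j$ and a compact box $\K\subset(0,T)\times\Omega_j$. In Steps 1--3 we suppress all jumps involving a site outside a ball of radius $CN$. By \eqref{eq:speed}, for large $C$ this changes nothing near $N\K$, except with vanishing probability.

\smallskip\noindent
\emph{Step 1: regularity at the scale $\sqrt N$.} We show that, locally uniformly in $y\in\R^d$,
\begin{equation}\label{eq:two}
\E\int_\K\big|W_N(t,x+y/\sqrt N)-W_N(t,x)\big|^2\le C|y|^2+o(1).
\end{equation}
Let $\lambda$ be the uniform measure on configurations, and let $F_t$ be the density of the law of $\eta_t$. Let $\sigma_{xy}$ exchange the values at $x$ and $y$, and put
$$
\mathcal D_{xy}=\int\big(\sqrt{F_t\circ\sigma_{xy}}-\sqrt{F_t}\big)^2d\lambda .
$$
The inequality $s\log(s'/s)\le s'-s-(\sqrt{s'}-\sqrt s)^2$ gives
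$$
\frac d{dt}\int F_t\log F_t\,d\lambda\le-\frac12\sum_{x,y}c(x,y)\mathcal D_{xy}+\sum_x\Big|\sum_y\big(c(y,x)-c(x,y)\big)\Big| .
$$
Only the $O(N^{d-1})$ sites near the interface or near the boundary of the ball contribute to the last sum. The initial entropy is $O(N^d)$. Hence
$$
\int_0^{TN}\sum_{x,y}c(x,y)\mathcal D_{xy}\,dt\le CN^d .
$$
Let $w\in\Z^d$ with $|w|=O(\sqrt N)$. By irreducibility, $\sigma_{x,x+w}$ is a product of $O(|w|)$ exchanges along bonds of positive rate. These exchanges preserve $\lambda$. By the triangle and Cauchy--Schwarz inequalities, the average of $\mathcal D_{x,x+w}$ over a macroscopic neighbourhood of $N\K$ is at most $C|w|^2/N$.

Now let
$$
Y=(\rho_\ell*\eta)(x+w)-(\rho_\ell*\eta)(x)=\sum_{x'}\rho_\ell(x-x')\big(\eta(x'+w)-\eta(x')\big).
$$
The exchange $\sigma_{x',x'+w}$ reverses the sign of $\eta(x'+w)-\eta(x')$ and changes $Y$ by $O(\ell^{-d})$. Making this change of variables and using the Cauchy--Schwarz inequality, we get
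$$
\E\big[(\eta(x'+w)-\eta(x'))\,Y\big]\le C\ell^{-d}+(\E Y^2)^{1/2}\,\mathcal D_{x',x'+w}^{1/2}.
$$
Summing against $\rho_\ell(x-x')$ yields $\E Y^2\le C\ell^{-d}+\sum_{x'}\rho_\ell(x-x')\mathcal D_{x',x'+w}$. This proves \eqref{eq:two}, since rounding $\sqrt Ny$ to a lattice vector costs $O(1/\ell)$.

\smallskip\noindent
\emph{Step 2: no oscillation along the drift.} We show that, for every $s\in\R$,
\begin{equation}\label{eq:drift}
\E\int_\K\big|W_N(t,x+sm_j/\sqrt N)-W_N(t,x)\big|\to0 .
\end{equation}
Choose $(t,x)$ uniformly in $\K$, independently of the process, and set
$$
U_N(\tau,y)=W_N(t+\tau/\sqrt N,\ x+y/\sqrt N).
$$
For $\varphi\in C_c^\infty(\R^d)$, the process $\tau\mapsto\int U_N\varphi\,dy$ is the sum of two terms. One is the time integral of the mollified particle current tested against $\nabla\varphi$, which is uniformly Lipschitz in $\tau$. The other is a martingale with variance $O(N^{-(d+1)/2})$. Together with \eqref{eq:two}, this shows that $U_N$ is close in mean to its space-time mollifications, uniformly for large $N$. So the laws of $U_N$ are tight in $L^2_{loc}(\R^{1+d})$.

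Let $U$ be a limit in law. By \eqref{eq:two}, $\nabla_yU\in L^2_{loc}$ almost surely. By Lemma~\ref{lem:block} with $k=0$, almost surely
$$
\pa_\tau U+m_j\cdot\nabla_y\theta(U)=0\quad\text{in }\R^{1+d}.
$$
Hence $U\in H^1_{loc}$. For a.e. $y$, the function $v(\tau,s)=U(\tau,y+sm_j)$ is then a bounded $H^1_{loc}$ solution of $\pa_\tau v+\pa_s\theta(v)=0$ on $\R^2$. By the chain rule, both $v(\tau,s)$ and $v(-\tau,-s)$ are entropy solutions. Oleinik's estimate gives $\pa_sv\ge-1/(2(\tau-\tau_0))$ for every $\tau_0<\tau$, so $\pa_sv\ge0$. The reflected solution gives $\pa_sv\le0$. Thus $U$ is invariant under translations along $m_j$, and \eqref{eq:drift} follows.

\smallskip\noindent
\emph{Step 3: the density is deterministic.} Let $0<\eps<1<K$. Let $V_N(t,x)$ be the average of $W_N(t,x+(sm_j+y)/\sqrt N)$ over $s\in(0,K)$ and $|y|<\eps$. By \eqref{eq:two} and \eqref{eq:drift},
$$
\E\int_\K|V_N-W_N|\le C\eps+o(1).
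$$
Since $m_j\ne0$, we have $V_N(t,x)=(a*\eta_{Nt})(Nx)$, where $a$ is a probability density with $a\le C/(K\eps^{d-1}N^{d/2})$.

We use the Efron--Stein inequality for the initial variables and the Poincar\'e inequality for the Poisson rings \cite[Theorem~18.7]{LP}. They bound a variance by the sum of the mean squared effects of flipping one initial variable, plus the integral, against the intensity, of the mean squared effect of adding one ring. Common rings never increase the number of discrepancies. So each of these perturbations changes $\eta_{Nt}$ at no more than two sites, and changes $a*\eta_{Nt}$ by at most $2\|a\|_{L^2}$ in $L^2(\R^d)$. There are $O(N^d)$ initial variables, and the total intensity is $O(N^{d+1})$. Therefore
$$
\int_{\R^d}\Var V_N(t,x)\,dx\le CN\|a\|_{L^2}^2\le\frac{CN^{1-d/2}}{K\eps^{d-1}}\le\frac C{K\eps^{d-1}} .
$$
This is where $d\ge2$ is used. Put $\overline W_N=\E W_N$. Letting $N\to\infty$, then $K\to\infty$, and then $\eps\to0$, we obtain
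\begin{equation}\label{eq:det}
\E\int_\K|W_N-\overline W_N|\to0 .
\end{equation}

\smallskip\noindent
\emph{Step 4: the mean is one-dimensional.} We return to the process on $\Z^d$. Let $y\perp\nu$ and $\delta>0$, and let $w$ be the lattice point given by Lemma~\ref{lem:lattice} for $Ny$. The translate $\eta(\cdot+w)$ has the law of the $(H-w)$-process with the corresponding Riemann datum. The set $H\triangle(H-w)$ is empty if $\nu$ is rational, and otherwise it is contained in $\{|x\cdot\nu|\le\delta\}$. By \eqref{eq:contr}, for large $N$,
$$
\|\E\eta_t(\cdot+w)-\E\eta_t\|_N\le C\delta,\qquad t\le TN .
$$
Replacing $w$ by $Ny$ changes $W_N$ by $O(R/\ell)$. Hence $\overline W_N(t,x+y)-\overline W_N(t,x)\to0$ in $L^1(\K)$, uniformly in $y\perp\nu$. Fix a smooth, compactly supported probability density $\varphi$ on $\nu^\perp$, and set
$$
v_N(t,s)=\int_{\nu^\perp}\overline W_N(t,y+s\nu)\,\varphi(y)\,dy .
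$$
With \eqref{eq:det} we get $\E\int_\K|W_N(t,x)-v_N(t,x\cdot\nu)|\to0$.

\smallskip\noindent
\emph{Step 5: compensated compactness.} Mollify \eqref{eq:microkato} with $\zeta=\xi^{j,k}$, rescale it, and integrate it against $\varphi$. This gives bounded functions $e_N,q_N$ of $(t,s)$ with $\pa_te_N+\pa_sq_N\le C$ away from $s=0$. By Murat's lemma \cite{Mu}, the left-hand side is precompact in $H^{-1}_{loc}$. By Lemma~\ref{lem:block} and Step 4,
$$
e_N-(v_N-k)^+\to0,\qquad q_N-Q_j(v_N,k)\cdot\nu\to0\qquad\text{in }L^2_{loc}.
$$
We can now follow Tartar \cite{Ta}. Denote by a bar the average with respect to a Young measure generated by $v_N$. The div-curl lemma, applied with the levels $0$ and $k$, gives
$$
(\bar v-k)\,\overline{Q_j(v,k)}\cdot\nu=\mu_j\big(\overline{\theta(v)}-\theta(k)\big)\,\overline{(v-k)^+}\quad\text{for all }k .
$$
Take $k=\bar v$. Since $\mu_j\neq0$ and $\theta$ is strictly concave, the Young measure is a Dirac mass.
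\end{proof}

\subsection{Traces are profile pairs}

Let $u(t,s)$ be as in Proposition~\ref{prop:compact}. It is a Kruzhkov solution on each half-line, so it has strong traces $p(t)=(p_1(t),p_2(t))$ at $s=0$. By \eqref{eq:RH}, $\mu_1\theta(p_1)=\mu_2\theta(p_2)$.

\begin{lemma}\label{lem:pairs}
For a.e. $t_0>0$, the pair $p(t_0)$ is a profile pair for $\nu$.
\end{lemma}

\begin{proof}
Since the traces are strong, there is a sequence $r\to0$ such that, for a.e. $t_0$, the function $u(t_0+r\tau,rs)$ converges in $L^1_{loc}$ to the step function $k(s)$ with values $k=p(t_0)$. Let $\xi$ be the glued process with these densities and with $A=H$. Put $L=\lfloor rN\rfloor$. By Lemma~\ref{lem:block}, as $N\to\infty$ along the subsequence that defines $u$,
$$
\frac1L\int_{Nt_0}^{Nt_0+2L}\E\|\eta_t-\xi_t\|_L\,dt\to\int_0^2\!\!\int_{\R^d}e^{-|y|}\big|u(t_0+r\tau,r\,y\cdot\nu)-k(y\cdot\nu)\big|\,dy\,d\tau .
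$$
Given $\eps>0$, the right-hand side is less than $\eps$ for a suitable $r$. So, for arbitrarily large $L$, there is a deterministic time $t$ with
$$
\E\|\eta_t-\xi_t\|_L+\E\|\eta_{t+L}-\xi_{t+L}\|_L\le\eps .
$$
Start the $H$-process $\zeta$ from $\xi_t$ at time $t$. By \eqref{eq:contr}, $\E\|\zeta_{t+L}-\eta_{t+L}\|_L\le C\eps$. By stationarity,
$$
\Delta_L(H,k)=\E\|\zeta_{t+L}-\xi_{t+L}\|_L\le(C+1)\eps .\qedhere
$$
\end{proof}

\subsection{The flux limiter}

\begin{theorem}\label{th:J}
Let $d\ge2$ and assume \eqref{eq:rates}. For every $\nu$ with $\mu_1\mu_2>0$ there is a unique $J(\nu)\in[0,\frac14\min_j|\mu_j|]$ such that every element of $\G_\nu$ is a profile pair. It is the limiting current through the interface in the Riemann problem with density $1$ upstream and $0$ downstream.
\end{theorem}

\begin{proof}
Let $u$ be a limit point for the datum $(1,0)$. For all values of the traces,
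$$
Q_1^-(p_1,\tfrac12)\cdot\nu_1\ge0,\qquad Q_2^+(p_2,\tfrac12)\cdot\nu_2\ge0 .
$$
So \eqref{eq:adm} with $k=\frac12$, integrated over a cone, gives $u\ge\frac12$ in phase $1$ and $u\le\frac12$ in phase $2$. By Lemma~\ref{lem:pairs}, there is a profile pair $\alpha$ with $\alpha_1\ge\frac12\ge\alpha_2$ and $\mu_1\theta(\alpha_1)=\mu_2\theta(\alpha_2)$. We define $J(\nu)$ as this common value.

Now let $u$ be a limit point for any Riemann datum. By Proposition~\ref{prop:profile}, its traces satisfy $\kappa(p,\alpha)\ge0$ a.e. By Lemma~\ref{lem:germ}(ii) they belong to $\G_\nu$, so $u$ is admissible. If the datum $b$ belongs to $\G_\nu$, then the stationary step function with values $b$ is admissible as well. By Theorem~\ref{th:uniq} it coincides with $u$. Lemma~\ref{lem:pairs} then shows that $b$ is a profile pair.

For the datum $(1,0)$, the traces of every limit point satisfy $p\in\G_\nu$ and $p_1\ge\frac12\ge p_2$, so the current is $\Phi(p)=J(\nu)$. If $J'$ is another number with the required property, the same argument applies to it and shows that this current is $J'$.
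\end{proof}

\section{General interfaces}\label{sec:curved}

\begin{theorem}\label{th:main}
Let $d\ge2$, assume \eqref{eq:rates} and \eqref{eq:good}, and let $J$ be the limiter of Theorem~\ref{th:J}. For every measurable $u_0:\R^d\to[0,1]$, problem \eqref{eq:law} has a unique admissible solution $u$. If the initial laws satisfy \eqref{eq:init}, then for every $t\ge0$ and $\varphi\in C_c(\R^d)$,
$$
\frac1{N^d}\sum_{x\in\Z^d}\varphi(x/N)\,\eta^N_{Nt}(x)\ \longrightarrow\ \int_{\R^d}\varphi(x)\,u(t,x)\,dx\qquad\text{in probability.}
$$
Moreover, $\E\int_\K|W_N-u|\to0$ for every compact $\K\subset[0,\infty)\times\R^d$.
\end{theorem}

\begin{proof}
Laws satisfying \eqref{eq:init} exist for every $u_0$. Let $\mathfrak m$ be a limit point. It is a local solution and satisfies \eqref{eq:RH}. By Theorem~\ref{th:J} and Proposition~\ref{prop:profile}, it satisfies \eqref{eq:adapted} for all $k\in\G_\nu$, at a.e. point where $\mu_1\mu_2>0$. By Proposition~\ref{prop:crit}, $\mathfrak m=\delta_u$ with $u$ admissible. By Theorem~\ref{th:uniq}, $u$ does not depend on the subsequence. Thus $\E W_N\to u$ and $\E W_N^2\to u^2$ weakly-$*$, which gives the last assertion.

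For smooth $\varphi$, the sum in the statement is a uniformly Lipschitz function of $t$ plus a martingale with variance $O(N^{-d-1})$. Its time averages converge, by what we have just proved. So it converges for every $t$, with $u(t,\cdot)$ the weakly continuous representative. Continuous $\varphi$ are handled by approximation.
\end{proof}

\begin{remark}
(i) The limiter does not depend on the curvature of $\Sigma$, on the position of $\Sigma$ relative to the lattice, or on $u_0$. Where $\mu_1\mu_2\le0$, the rates $c_{12}$ and $c_{21}$ have no effect on the limit.

\smallskip\noindent
(ii) For $\mu_1,\mu_2>0$, counting the bonds that cross the hyperplane gives
$$
J(\nu)\le\sum_zc_{12}(z)\,(z\cdot\nu)^+ .
$$
So a sufficiently slow membrane is macroscopically visible, even when $m_1=m_2$. The limit then differs from the Kruzhkov solution for suitable data.
\end{remark}

\section{Conclusion}

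We have shown that asymmetric exclusion across an interface has a deterministic Euler limit in every dimension $d\ge2$. The whole effect of the interface is described by one function $J$ of the normal direction. As in \cite{AM}, the states on the interface are recovered from the traces by comparison with profiles. The additional work lies in producing these profiles without any knowledge of the invariant measures.

We do not obtain a formula for $J$, and none is known for the slow bond in dimension one. The irreducibility in \eqref{eq:rates} excludes totally asymmetric kernels. The initial laws are product measures, as in \cite{Re}. Assumption \eqref{eq:good} excludes interfaces that have a rational normal on a set of positive measure without being locally flat there.

\end{document}
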